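\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dm}{\mathfrak{d}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\HH}{\mathrm{H}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\parindent=0in
\title[On Bochner's bound for weighted manifolds]{On Bochner's bound and its rigidity for complete weighted manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

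\begin{abstract}
We prove that a complete weighted $n$-manifold with non-negative Bakry--\'Emery curvature has first Betti number at most $n$, with equality only for flat tori with constant weight. Nothing is assumed on the weight. More generally, every finitely generated solvable subquotient of the fundamental group has Hirsch length at most $n$, and at most $n-1$ unless the manifold is compact and flat. Every torsion-free nilpotent group of Hirsch length $n-1$ occurs.

Moreover, we extend the Cheeger--Gromoll structure theorem from closed manifolds to manifolds of finite weighted volume. The proofs count the directions in which the gradient estimate for the heat flow is asymptotically sharp.
\end{abstract}
\maketitle

\section{Introduction}
By a theorem of Bochner \cite{Bochner}, a closed $n$-manifold $M$ with $\Ric\geq0$ satisfies
\begin{equation}\label{eq:bochner}
b_1(M)\coloneqq\dim H_1(M;\R)\leq n,
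\end{equation}
and only flat tori attain equality. Milnor \cite{Milnor} extended \eqref{eq:bochner} to complete manifolds by volume comparison, and for open manifolds the bound improves to $n-1$; see Anderson \cite{Anderson}.

For a weighted manifold $(M,g,\m)$ with $\m=e^{-f}\mathrm{vol}_g$, the corresponding hypothesis is $\Ric_\m\coloneqq\Ric+\nabla^2f\geq0$. The closed case goes back to Lichnerowicz \cite{Lich}; see also Lott \cite{Lott}. In the open case, the bounds known to us restrict $f$. Wei and Wylie \cite[Theorem 4.4]{WW} proved $b_1\leq n$ when $f$ is convex and attains its minimum, and $b_1\leq n+4k$ when $|f|\leq k$. Yang \cite{Yang} improved the latter to $b_1\leq n$. These results rest on polynomial growth of the weighted volume, which fails already on $\R^n$ with a linear $f$. Wei and Wylie asked whether their description of the fundamental group survives for arbitrary $f$, and observed that this would need another method.

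We are concerned with the quantitative side of that problem: does \eqref{eq:bochner} hold for arbitrary $f$, and when is it attained? The answer is the classical one.

\begin{theorem}\label{thm:betti}
Let $(M,g,\m)$ be a complete weighted $n$-manifold with $\Ric_\m\geq0$. Then $b_1(M)\leq n$. Equality holds if and only if $(M,g)$ is a flat torus and $f$ is constant.
\end{theorem}

This is a special case of a bound on the Hirsch length $h(\Gamma)$, that is, the number of infinite factors in a subnormal series of $\Gamma$ with finite or cyclic factors.

\begin{theorem}\label{thm:hirsch}
Let $(M,g,\m)$ be as above, and let $\Gamma$ be a finitely generated, virtually solvable quotient of a subgroup of $\pi_1(M)$. Then $\Gamma$ is virtually nilpotent and $h(\Gamma)\leq n$. If $h(\Gamma)=n$, then $M$ is compact and flat, and $f$ is constant.
\end{theorem}

We do not treat the separate, qualitative question of whether all finitely generated subgroups of $\pi_1(M)$ are virtually solvable.

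\subsection{Sharp gradient estimates and the rank of the deck group}
Our rigidity argument draws on the work of Li \cite{Li}. The condition $\Ric_\m\geq0$ says that the heat flow contracts the Wasserstein distance or, dually, that it contracts gradients. Li relates the equality cases of the two statements and shows that equality forces a line to split off; for the gradient estimate see also Ambrosio--Bru\'e--Semola \cite{ABS}. The point for us is that this way of detecting a line does not use Laplacian comparison, and so needs no bound on the growth of $f$.

For the bound on the rank we use a counting principle. To a point $y$ and a time $\tau$ we attach a number $\dm(y,\tau)\in[0,n]$, which measures in how many directions at $y$ the gradient estimate is sharp up to time $\tau$. It is the trace of the Fisher metric of the heat kernel, studied for Ricci flows by Bamler \cite{Bamler} and Chow--Koirala \cite{CK}. We show that along a covering with nilpotent deck group $\Gamma$ this number drops by at least $h(\Gamma)$; see Theorem~\ref{thm:rank}.

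The drop cannot be read off at one scale. Some deck transformations may have displacement decaying faster than any power of $t$ along the diffusion, and the heat flow forgets these directions long before time $t$. Others may act like screw motions, and at a typical point they become visible only at scales close to $\sqrt t$. We separate the two kinds by a normal subgroup that depends on $t$. We count the first kind at a fixed scale, and the second kind in the quotient at a scale slightly below $\sqrt t$. The two counts can be added because $\dm$ is monotone in $\tau$.

\subsection{On manifolds of finite weighted volume}
If the base has infinite volume, then it keeps a positive amount of $\dm$ for itself, and the bound improves to $n-1$. If it has finite volume, then asymptotic sharpness can be moved into a compact set. There it becomes exact, and the splitting criterion of \cite{Li} applies.

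\begin{theorem}\label{thm:finite}
Let $(M,g,\m)$ be a complete weighted manifold with $\Ric_\m\geq0$ and $\m(M)<\infty$, and let $X\to M$ be a normal covering with deck group $\Gamma$. Then $X$ is isomorphic to a product
\[
(\R^k,|\cdot|,\mathcal L^k)\times(Z,g_Z,\m_Z),\qquad \m_Z(Z)<\infty,
\]
and $\Gamma$ is an extension of a $k$-dimensional crystallographic group by a finite normal subgroup. In particular, $\pi_1(M)$ is finitely generated and virtually abelian.
\end{theorem}

For closed $M$ this is the theorem of Cheeger--Gromoll \cite{CG} and Lichnerowicz \cite{Lich}. The usual proof splits off a geodesic line, which for general weights requires a bound on $f$; see \cite{FLZ,WW}. No such bound is available here.

Finally, Theorem~\ref{thm:hirsch} is optimal for every nilpotent group.

\begin{theorem}\label{thm:example}
A finitely generated torsion-free nilpotent group $\Gamma$ is the fundamental group of a complete weighted $n$-manifold with $\Ric_\m\geq0$ if and only if $h(\Gamma)\leq n-1$ or $\Gamma\cong\Z^n$. If $h(\Gamma)=n-1\geq1$, one can arrange $\Ric_\m>0$.
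\end{theorem}

Thus two unweighted statements do fail. Open manifolds with $b_1=n-1$ need not be flat, in contrast with \cite{Ye}. Also, a filiform lattice of Hirsch length $n-1$ has growth degree $1+\frac12(n-1)(n-2)$, which exceeds Milnor's bound $n$ for $n\geq5$.

\section{Preliminaries}
\subsection*{Notations and conventions}
All weighted manifolds are smooth, connected, complete, without boundary, and satisfy $\Ric_\m\geq0$. A group \emph{acts by deck transformations} if it acts freely and properly discontinuously by isometries preserving $f$. The quotient by any subgroup is then again such a weighted manifold.

We write $\Delta$ for the weighted Laplacian, $P_t=e^{t\Delta}$ for the heat semigroup, $p_t$ for its kernel, and $\nu_t^y\coloneqq p_t(y,\cdot)\m$. The diffusion generated by $\Delta$ is $(Y_t)$. Unless another starting point is named, it starts at a fixed point $x$, and $\nu_t\coloneqq\nu^x_t$. Its projection to a quotient is the diffusion of that quotient. We denote mutual information by $\II(\cdot\,;\cdot)$ and conditional Shannon entropy by $\HH(\cdot\,|\,\cdot)$. The latter is only used when the conditional laws are discrete. The letter $C_n$ stands for constants depending only on $n$.

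\subsection{Contraction and gradient estimates}
We recall the following consequences of $\Ric_\m\geq0$; see \cite[Sections 3.2, 4.7, 5.6, 9.7]{BGL}. The diffusion does not explode, and for bounded $F$, Lipschitz wherever $\nabla F$ appears,
\begin{gather}
W_2(\mu P_t,\mu'P_t)\leq W_2(\mu,\mu'),\qquad |\nabla P_tF|\leq P_t|\nabla F|,\label{eq:contr}\\
2t|\nabla P_tF|^2\leq P_tF^2-(P_tF)^2\leq 2tP_t|\nabla F|^2.\label{eq:poinc}
\end{gather}
In dual form, Wang's Harnack inequality \cite{Wang} states that for $q>1$
\begin{equation}\label{eq:renyi}
\int\Big(\frac{p_t(y,\cdot)}{p_t(z,\cdot)}\Big)^q\d\nu_t^z\leq\exp\Big(\frac{q(q-1)d^2(y,z)}{4t}\Big).
\end{equation}
Letting $q\to1$, respectively taking $q=2$, gives for every Borel set $A$
\begin{equation}\label{eq:harnack}
\ent(\nu_t^y|\nu_t^z)\leq\frac{d^2(y,z)}{4t},\qquad \nu_t^z(A)\geq e^{-d^2(y,z)/2t}\,\nu_t^y(A)^2.
\end{equation}
The curve $t\mapsto\nu_t$ is $W_2$-continuous on $[0,\infty)$, and $W_2(\nu_t,\nu_{t+1})\leq W_2(\nu_0,\nu_1)$ by \eqref{eq:contr}. Hence
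\begin{equation}\label{eq:drift}
\big(\E\, d^2(x,Y_t)\big)^{1/2}=O(t)\quad\text{as }t\to\infty.
\end{equation}
Although the heat kernel may travel at linear speed, it stays concentrated. The next estimate is the weighted version of Bamler's concentration bound \cite[Section 3]{Bamler}. A proof is given in the appendix.

\begin{proposition}\label{prop:conc}
If $Y,Y^*$ are independent diffusions starting at the same point, then $\E\exp\big(d^2(Y_t,Y^*_t)/16t\big)\leq C_n$. In particular, $\E\, d^2(Y_t,Y_t^*)\leq C_nt$.
\end{proposition}

\subsection{Counting sharp directions}
Let $X$ be a weighted $n$-manifold and $v\in T_yX$. By \eqref{eq:poinc}, the functional $F\mapsto \langle\nabla P_\tau F(y),v\rangle$ extends to $L^2(\nu_\tau^y)$, and it vanishes on constants. Its squared norm $J_\tau(v)$ is a quadratic form in $v$, with $2\tau J_\tau(v)\leq|v|^2$.

\begin{definition}
The \emph{dimension of $X$ at $y$ and time $\tau$} is $\dm_X(y,\tau)\coloneqq2\tau\tr J_\tau(y)\in[0,n]$.
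\end{definition}

For a countable Borel partition $\mathcal A$ of $X$, whose null sets we discard, Bessel's inequality gives
\begin{equation}\label{eq:partition}
\sum_{A\in\mathcal A}\frac{|\nabla P_\tau1_A|^2}{P_\tau1_A}(y)\leq\tr J_\tau(y).
\end{equation}
Along a refining sequence of finite partitions generating the Borel sets, the left side increases to the right side by martingale convergence.

The first part of the next lemma is due, for Ricci flows, to Chow--Koirala \cite{CK}, who derive it from the Poincar\'e inequality of Hein--Naber \cite{HN}. The last part corresponds to Bamler's estimate for the pointed Nash entropy \cite[Section 5]{Bamler}.

\begin{lemma}\label{lem:dim}
For every $y\in X$ the following hold.
\begin{enumerate}
\item The function $\tau\mapsto\dm_X(y,\tau)$ is non-increasing.
\item $\tr J_{\tau+s}(y)\leq P_s(\tr J_\tau)(y)$ for all $s,\tau>0$.
\item If $Y$ starts at $y$ and $0<s<t$, then
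\[
\II(Y_s;Y_t)=\int_0^s\frac{\E\,\dm_X(Y_\sigma,t-\sigma)}{2(t-\sigma)}\d\sigma\leq\frac n2\log\frac t{t-s}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $F$ be bounded, $s<t$ and $G\coloneqq P_{t-s}F$. Both halves of \eqref{eq:poinc} together give
\[
\Var_{\nu_s^y}G\leq2sP_s|\nabla G|^2(y)\leq\frac s{t-s}\big(\Var_{\nu_t^y}F-\Var_{\nu_s^y}G\big).
\]
Thus $\Var_{\nu^y_s}G\leq\frac st\Var_{\nu_t^y}F$. As $P_tF=P_sG$, we get $tJ_t\leq sJ_s$.

(2) For $u=P_\tau1_A$, \eqref{eq:contr} and the Cauchy--Schwarz inequality give $|\nabla P_su|^2/P_su\leq P_s(|\nabla u|^2/u)$. Sum over a partition and refine it.

(3) The function $u(\sigma,\cdot)=P_{t-\sigma}1_A$ satisfies $(\partial_\sigma+\Delta)(u\log u)=|\nabla u|^2/u$, and $u\log u$ is bounded. Apply It\^o's formula on $[0,s]$ and sum over a finite partition. This gives the identity with $Y_t$ replaced by the cell containing it, and with the left side of \eqref{eq:partition} in place of the trace. Refining the partition, we conclude by monotone convergence.
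\end{proof}

\subsection{Nilpotent groups}\label{sec:nil}
Let $\Gamma$ be finitely generated, torsion-free and nilpotent, with $h\coloneqq h(\Gamma)$. The \emph{isolator} of a subgroup $G$ is the set $\sqrt G$ of elements having a positive power in $G$. It is a subgroup containing $G$ with finite index; see \cite[Chapter 2]{LR}. It follows that:
\begin{itemize}
\item a proper inclusion of isolators increases the Hirsch length;
\item if some elements generate a subgroup of finite index, then so do any positive powers of them.
\end{itemize}
Let $S\ni1$ be a finite symmetric generating set. For every $E\subset\Gamma$,
\begin{equation}\label{eq:closure}
\Lambda(E)\coloneqq\sqrt{\langle gbg^{-1}:b\in E,\ g\in S^h\rangle}
\end{equation}
is normal, and $\Gamma/\Lambda(E)$ is torsion-free. Indeed, among the isolators obtained with $S^0,\dots,S^{h+1}$ two consecutive ones agree. That isolator is normalized by $S$, so it equals all the later ones.

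Suppose now that $\Gamma$ acts on $X$ by deck transformations, and put
\[
N_\Gamma(y,r)\coloneqq\#\{\gamma\in\Gamma:d(y,\gamma y)\leq r\}.
\]
We use this notation for arbitrary deck groups as well. We say that $\Gamma$ is \emph{$r$-short at $y$} if the elements counted by $N_\Gamma(y,r)$ generate a subgroup of finite index. The following lemma is a discrete Brunn--Minkowski inequality, also proved in the appendix.

\begin{lemma}\label{lem:BM}
If $\Gamma$ is $r$-short at $y$ and $\rho'\geq\rho\geq r$, then
\[
\log N_\Gamma(y,\rho')\geq\log N_\Gamma(y,\rho)+h\log(\rho'/\rho)-C,
\]
where $C$ depends only on $h$.
\end{lemma}

\section{Sharp directions and the rank of the deck group}
In this section $\Gamma$ acts by deck transformations on a weighted $n$-manifold $X$, $M\coloneqq X/\Gamma$, and $\bar Y$ is the projection of $Y$ to $M$. We prove the following inequality.

\begin{theorem}\label{thm:rank}
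Let $\Gamma$ be finitely generated, torsion-free and nilpotent. Put $h\coloneqq h(\Gamma)$ and $K\coloneqq3\cdot15^h$. Then
\[
h+\frac1K\limsup_{t\to\infty}\E\,\dm_M(\bar Y_t,Kt)\leq n.
\]
\end{theorem}

\subsection{Entropy along the fibres}
In this subsection $\Gamma$ is arbitrary. The first result compares the Wasserstein speeds of the heat flows on $X$ and on $M$. Its proof combines ideas of Brooks \cite{Brooks} and Kaimanovich--Vershik \cite{KV}.

\begin{proposition}\label{prop:subexp}
We have $\log N_\Gamma(x,R)=o(R)$ as $R\to\infty$.
\end{proposition}
\begin{proof}
Let $\lambda$ be the bottom of the spectrum of $-\Delta$ on $M$, and fix $\varepsilon>0$.
\smallskip

\textbf{Step 1}: an almost optimal initial measure on $X$.

Let $D\subset X$ be a Borel fundamental domain and $\chi\coloneqq(P_\theta1_D)^{1/2}$. Then $\sum_\gamma(\chi\circ\gamma)^2=1$, and $\sum_\gamma|\nabla(\chi\circ\gamma)|^2\leq n/8\theta$ by \eqref{eq:partition}. If $\varphi\in C_c^\infty(M)$ has unit $L^2$-norm, then so does $\varphi\chi$ on $X$, and
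\[
\|\nabla(\varphi\chi)\|_{L^2(X)}\leq\|\nabla\varphi\|_{L^2(M)}+(n/8\theta)^{1/2}.
\]
Taking $\theta$ large and cutting off, we find $\psi\in C_c^\infty(X)$ with $\int\psi^2\d\m=1$ and $4\int|\nabla\psi|^2\d\m\leq4\lambda+\varepsilon$.
\smallskip

\textbf{Step 2}: comparison of entropies.

Let $u_t\coloneqq P_t\psi^2$ and $\mu_t\coloneqq u_t\m$. The projection $\bar\mu_t$ is a heat flow on $M$, with density $\bar u_t=\sum_\gamma u_t\circ\gamma$. Along a heat flow the entropy is finite and decreases at the rate $4\int|\nabla\sqrt{u_t}|^2\d\m$, which is the squared Wasserstein speed \cite{AGS}. By \eqref{eq:contr} this rate is non-increasing. So it is at most $4\lambda+\varepsilon$ on $X$, whereas on $M$ it is at least $4\lambda$. Hence, for some $C=C(\psi)>0$,
\[
\int\log(\bar u_t/u_t)\d\mu_t=\ent(\bar\mu_t)-\ent(\mu_t)\leq\eta\coloneqq C+\varepsilon t.
\]
The integrand is non-negative, so $A\coloneqq\{\log(\bar u_t/u_t)\leq2\eta\}$ satisfies $\mu_t(A)\geq\frac12$. Since $u_t/\bar u_t$ sums to $1$ over each orbit, an orbit meets $A$ in at most $e^{2\eta}$ points.

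Let $\psi$ be supported in $B(x,\rho)$. If $d(x,\gamma x)\leq R$, then $\mu_t(\gamma A)\geq\frac14e^{-(R+2\rho)^2/2t}$ by \eqref{eq:harnack}. Summing over such $\gamma$ gives
\[
\log N_\Gamma(x,R)\leq\log4+2C+2\varepsilon t+\frac{(R+2\rho)^2}{2t}.
\]
With $t=R/\sqrt\varepsilon$ we obtain $\limsup_{R\to\infty} R^{-1}\log N_\Gamma(x,R)\leq3\sqrt\varepsilon$.
\end{proof}

For the diffusion starting at $y$, define the \emph{fibre entropy}
\[
H_\Gamma(y,\tau)\coloneqq\HH(Y_\tau\,|\,\bar Y_\tau).
\]
Since conditioning reduces entropy, $H_\Lambda\leq H_\Gamma$ for every subgroup $\Lambda$. For the same reason, $\E\, H_\Gamma(Y_t,\tau)\leq H_\Gamma(x,t+\tau)$ for the diffusion starting at $x$.

\begin{lemma}\label{lem:fibre}
Let $Y,Y^*$ be independent diffusions starting at $y$, and let $0<\tau'<\tau$.
\begin{enumerate}
\item $H_\Gamma(y,\tau)\geq\log N_\Gamma(y,\rho)-\rho^2/4\tau$ for all $\rho>0$.
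\item $H_\Gamma(y,\tau)\leq C_n+\E\log N_\Gamma(Y_\tau,R)$, where $R\coloneqq2\sqrt\tau+2d(Y_\tau,Y_\tau^*)$. Moreover, $\E R^2\leq C_n\tau$.
\item The function $t\mapsto H_\Gamma(y,t)$ is finite, non-decreasing and $o(t)$ as $t\to\infty$.
\item We have
\[
H_\Gamma(y,\tau)-\E\, H_\Gamma(Y_{\tau-\tau'},\tau')=\int_{\tau'}^\tau\E\big[\dm_X(Y_{\tau-\theta},\theta)-\dm_M(\bar Y_{\tau-\theta},\theta)\big]\frac{\mathrm d\theta}{2\theta}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $G$ be independent of $Y$ and uniform on $\{\gamma:d(y,\gamma y)\leq\rho\}$, and put $W\coloneqq GY_\tau$. By \eqref{eq:harnack}, $\II(G;W)\leq\rho^2/4\tau$. Given $W$, the variables $G$ and $Y_\tau$ determine each other. Also $W$ determines $\bar Y_\tau$. Thus $\HH(G|W)\leq H_\Gamma(y,\tau)$. Now use $\log N_\Gamma(y,\rho)=\II(G;W)+\HH(G|W)$.

(2) Let $\ell\coloneqq1+\lfloor d(Y_\tau,Y_\tau^*)/\sqrt\tau\rfloor$. By Proposition~\ref{prop:conc}, $\E\ell^2\leq C_n$, so the entropy of $\ell$ is at most $C_n$. Given $\bar Y_\tau$, $Y_\tau^*$ and $\ell$, the point $Y_\tau$ lies in the intersection of its orbit with $B(Y_\tau^*,\ell\sqrt\tau)$. This set has at most $N_\Gamma(Y_\tau,R)$ elements. Conditioning on the independent variable $Y^*_\tau$ does not change the fibre entropy, and the claim follows.

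(3) We have $N_\Gamma(z,R)\leq N_\Gamma(y,R+2d(y,z))$. So finiteness and the bound $o(t)$ follow from (2), \eqref{eq:drift} and Proposition~\ref{prop:subexp}. Given the path $\omega$ of $\bar Y$ on $[t,t+s]$, the points $Y_t$ and $Y_{t+s}$ determine each other by path lifting. Given $\bar Y_t$, the path $\omega$ is independent of $Y_t$. Hence
\[
\HH(Y_{t+s}|\bar Y_{t+s})\geq\HH(Y_{t+s}|\omega)=\HH(Y_t|\omega)=\HH(Y_t|\bar Y_t).
\]

(4) Put $s\coloneqq\tau-\tau'$. The left side equals $\II(Y_s;Y_\tau|\bar Y_\tau)$, which is $\II(Y_s;Y_\tau)-\II(Y_s;\bar Y_\tau)$ by the chain rule. The law of $\bar Y_\tau$ given $Y_s$ depends only on $\bar Y_s$, so $\II(Y_s;\bar Y_\tau)=\II(\bar Y_s;\bar Y_\tau)$. Apply Lemma~\ref{lem:dim}(3) on $X$ and on $M$.
\end{proof}

\subsection{The drop of dimension along a covering}
For $T>0$ set
\[
D^T_X(\theta)\coloneqq\frac1T\int_T^{2T}\E\,\dm_X(Y_t,\theta)\d t.
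\]
For a quotient of $X$ we use the same definition with the projected diffusion. These functions take values in $[0,n]$ and are non-increasing in $\theta$.

\begin{proposition}\label{prop:drop}
Let $\Gamma$ be finitely generated, torsion-free and nilpotent, of Hirsch length $h$, and let $0<\tau'<\tau\leq T$. Suppose that for each $t\in[T,2T]$, $\Gamma$ is $2\sqrt{\tau'}$-short at $Y_t$ with probability at least $1-\varepsilon$. Then
\[
D^T_X(\tau')-D^T_M(\tau)\geq(1-\varepsilon)h-\frac{C+2\frac\tau TH_\Gamma(x,3T)}{\log(\tau/\tau')}-\frac{2n\tau}T,
\]
where $C$ depends only on $n$ and $h$.
\end{proposition}
\begin{proof}
Put $a(t,\theta)\coloneqq\E\, H_\Gamma(Y_t,\theta)$ and fix $t\in[T,2T]$. Apply Lemma~\ref{lem:fibre}(2) at the point $Y_{t-\tau'}$. We get a random radius $R\geq2\sqrt{\tau'}$ with $\E R^2\leq C\tau'$ and
\[
a(t-\tau',\tau')\leq C+\E\log N_\Gamma(Y_t,R).
\]
Lemma~\ref{lem:fibre}(1), applied at $Y_t$ with $\rho=R+\sqrt\tau$, gives
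\[
a(t,\tau)\geq\E\log N_\Gamma(Y_t,R+\sqrt\tau)-C.
\]
The difference of the two logarithms is always non-negative. If $\Gamma$ is $2\sqrt{\tau'}$-short at $Y_t$, then by Lemma~\ref{lem:BM} it is at least $\frac h2\log(\tau/\tau')-h\log(R/\sqrt{\tau'})-C$. The variable $\log(R/\sqrt{\tau'})$ is positive and has expectation at most $C$. Therefore
\begin{equation}\label{eq:gain}
a(t,\tau)-a(t-\tau',\tau')\geq(1-\varepsilon)\frac h2\log\frac\tau{\tau'}-C.
\end{equation}

We now bound the average of the left side over $t\in[T,2T]$ from above. By Lemma~\ref{lem:fibre}(4) and the Markov property,
\[
a(t,\tau)-a(t+\tau-\tau',\tau')=\int_{\tau'}^\tau\E\big[\dm_X(Y_{t+\tau-\theta},\theta)-\dm_M(\bar Y_{t+\tau-\theta},\theta)\big]\frac{\mathrm d\theta}{2\theta}.
\]
Shifting the time interval by at most $\tau$ changes the average of either dimension by at most $n\tau/T$. By monotonicity in $\theta$, the average of this expression is thus at most
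\[
\Big(D^T_X(\tau')-D^T_M(\tau)+\frac{2n\tau}T\Big)\frac12\log\frac\tau{\tau'}.
\]
The remaining term $a(t+\tau-\tau',\tau')-a(t-\tau',\tau')$ telescopes. Its average is at most $\frac\tau TH_\Gamma(x,3T)$, because $0\leq a(\sigma,\tau')\leq H_\Gamma(x,3T)$ whenever $\sigma+\tau'\leq3T$. Comparing with \eqref{eq:gain} finishes the proof.
\end{proof}

\subsection{Short elements at typical points}
Two lemmas will let us check the hypothesis of Proposition~\ref{prop:drop}.

\begin{lemma}\label{lem:mass}
For $\varepsilon\in(0,1)$ there is $Q=Q(n,\varepsilon)$ such that, whenever $t\geq Qr^2$,
\[
\nu_t\big(B(Y_t,r)\big)\geq\beta\coloneqq(r^2/t)^{2n/\varepsilon}
\]
with probability at least $1-\varepsilon$.
\end{lemma}
\begin{proof}
Let $Y^*$ agree with $Y$ until time $t-\tau'$ and move independently afterwards. By Proposition~\ref{prop:conc}, we can take $\tau'=\varepsilon r^2/C_n$ so that $d(Y_t,Y_t^*)<r$ with probability at least $1-\varepsilon/2$. By data processing and Lemma~\ref{lem:dim}(3), $\II(Y_t;Y_t^*)\leq\frac n2\log(t/\tau')$.

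Let $A\coloneqq\{y:\nu_t(B(y,r))<\beta\}$. The set $\{(y,z):y\in A,\ d(y,z)<r\}$ has mass at least $\nu_t(A)-\varepsilon/2$ under the law of $(Y_t,Y_t^*)$. Under $\nu_t\otimes\nu_t$ it has mass at most $\beta$. Testing the relative entropy on this set gives, for $Q$ large,
\[
\Big(\nu_t(A)-\frac\varepsilon2\Big)\log\frac1\beta\leq\frac n2\log\frac t{\tau'}+\log2\leq n\log\frac t{r^2}.
\]
Hence $\nu_t(A)\leq\varepsilon$.
\end{proof}

\begin{lemma}\label{lem:powers}
Suppose that $\nu_\theta^w(B(y,r))\geq\beta>0$ and that $\gamma\in\Gamma$ satisfies $d(w,\gamma w)\leq\frac12\beta^2\sqrt\theta$. Then $d(y,\gamma^my)<2r$ for some $m\geq1$.
\end{lemma}
\begin{proof}
For $0\leq m\leq2/\beta^2$ we have $d(w,\gamma^mw)\leq\sqrt\theta$. So $\nu_\theta^w(\gamma^{-m}B(y,r))>\beta^2/2$ by \eqref{eq:harnack}. There are more than $2/\beta^2$ such integers $m$, so two of these balls meet.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rank}}
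Fix $\varepsilon\in(0,1)$, $\tau_0>1$ and a finite symmetric generating set $S\ni1$. Let $T_0$ be large. All asymptotic notation refers to $T_0\to\infty$, with $X,\Gamma,S,x,\varepsilon,\tau_0$ fixed. We divide the proof into five steps.
\smallskip

\textbf{Step 1}: the subgroup of rapidly collapsing elements.

Put $L\coloneqq21+16n/\varepsilon$. For $0\leq i\leq h$ put $s_i\coloneqq3\cdot15^iT_0$ and
\[
\Omega_i\coloneqq\Big\{w\in X:\int e^{d^2(w,z)/16s_i}\d\nu_{s_i}(z)\leq T_0^5\Big\}.
\]
By Proposition~\ref{prop:conc}, $\nu_{s_i}(X\setminus\Omega_i)\leq C_nT_0^{-5}$.

Start with $\Lambda_0\coloneqq\{1\}$. Given $\Lambda_i$, suppose there are $w_i\in\Omega_i$ and $b_i\in\Gamma\setminus\Lambda_i$ with $d(w_i,b_iw_i)\leq T_0^{-L}$. Then put $\Lambda_{i+1}\coloneqq\Lambda(\{b_0,\dots,b_i\})$, as in \eqref{eq:closure}. Otherwise stop. The Hirsch length increases at each step, so we stop at some $i\leq h$. Set
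\[
\Lambda\coloneqq\Lambda_i,\qquad T\coloneqq15^iT_0,\qquad X'\coloneqq X/\Lambda.
\]
The torsion-free nilpotent group $\Gamma'\coloneqq\Gamma/\Lambda$ acts on $X'$ by deck transformations with quotient $M$, and $h=h(\Lambda)+h(\Gamma')$. We mark projections to $X'$ with a prime.
\smallskip

\textbf{Step 2}: counting $\Lambda$ at a fixed scale.

Let $t\in[T,2T]$. Let $B=B(y,1)$ be a ball with $\nu_t(B)\geq\beta\coloneqq t^{-2n/\varepsilon}$. By Lemma~\ref{lem:mass}, $y=Y_t$ has this property with probability at least $1-\varepsilon$.

Fix $j<i$ and $g\in S^h$. Since $s_j\leq T/5$, we have $\theta\coloneqq t-s_j\geq4s_j$. By \eqref{eq:harnack} and the definition of $\Omega_j$, every Borel set $A$ satisfies
\[
\nu_t(A)=\int\nu_\theta^z(A)\d\nu_{s_j}(z)\leq T_0^5\,\nu_\theta^{w_j}(A)^{1/2}.
\]
Again by \eqref{eq:harnack}, $\nu_t(g^{-1}B)=\nu_t^{gx}(B)\geq\beta^2/2$ for $T_0$ large. Taking $A=g^{-1}B$, we obtain
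\[
\nu_\theta^{gw_j}(B)\geq\tfrac14T_0^{-10}\beta^4.
\]
The element $gb_jg^{-1}$ moves $gw_j$ by at most $T_0^{-L}$, and $T_0^{-L}=o(T_0^{-20}\beta^8)$. By Lemma~\ref{lem:powers}, a positive power of it moves $y$ by less than $2$. These powers generate a subgroup of finite index in $\Lambda$, so $\Lambda$ is $2$-short at $y$.

Apply Proposition~\ref{prop:drop} to $\Lambda$, with $\tau'=1$ and $\tau=\tau_0$. By Lemma~\ref{lem:fibre}(3), $H_\Lambda(x,3T)\leq H_\Gamma(x,3T)=o(T)$, uniformly in $\Lambda$. Hence
\begin{equation}\label{eq:fast}
D^T_X(1)-D^T_{X'}(\tau_0)\geq(1-\varepsilon)h(\Lambda)-\frac C{\log\tau_0}-o(1),
\end{equation}
with $C$ depending only on $n$ and $h$.
\smallskip

\textbf{Step 3}: $H_{\Gamma'}(x',3T)=O(\log T)$.

Let $s\coloneqq3T=s_i$ and $\tau'\coloneqq T_0^{-2L-6}$. Parts (4) and (2) of Lemma~\ref{lem:fibre}, applied on $X'$, give
\[
H_{\Gamma'}(x',s)\leq\frac n2\log\frac s{\tau'}+C_n+\E\log N_{\Gamma'}(Y'_s,R),\qquad\E R^2\leq C_n\tau'.
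\]
Suppose that $Y_s\in\Omega_i$ and $R\leq T_0^{-L}$. A coset counted by $N_{\Gamma'}(Y'_s,R)$ contains an element moving $Y_s$ by at most $T_0^{-L}$. This element lies in $\Lambda$, because the construction stopped at $i$. So $N_{\Gamma'}(Y_s',R)=1$ outside an event of probability $O(T_0^{-5})$.

In any case $N_{\Gamma'}(Y'_s,R)\leq N_\Gamma(x,R+2d(x,Y_s))$. The logarithm of the right side has $L^2$-norm $O(T_0)$, by Proposition~\ref{prop:subexp} and \eqref{eq:drift}. By the Cauchy--Schwarz inequality, the expectation above is $O(T_0^{-3/2})$.
\smallskip

\textbf{Step 4}: counting $\Gamma'$ at a large scale.

Put $\kappa\coloneqq\varepsilon/16n$, $\tau'\coloneqq T^{1-\kappa}$ and $\tau\coloneqq T^{1-\kappa/2}$, and let $t\in[T,2T]$. By Lemma~\ref{lem:mass}, with probability at least $1-\varepsilon$,
\[
\nu_t\big(B(Y_t,\sqrt{\tau'})\big)\geq\beta\coloneqq2^{-2n/\varepsilon}T^{-1/8}.
\]
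Since $\beta^2\sqrt t\to\infty$, Lemma~\ref{lem:powers} applies with $w=x$ and $\theta=t$ to every element of $S$. On this event, $\Gamma$ is therefore $2\sqrt{\tau'}$-short at $Y_t$, and so is $\Gamma'$ at $Y'_t$. Proposition~\ref{prop:drop} for $\Gamma'$, together with Step 3, yields
\begin{equation}\label{eq:slow}
D^T_{X'}(T^{1-\kappa})-D^T_M(T^{1-\kappa/2})\geq(1-\varepsilon)h(\Gamma')-o(1).
\end{equation}

\textbf{Step 5}: adding the two counts.

By monotonicity, $D^T_{X'}(\tau_0)\geq D^T_{X'}(T^{1-\kappa})$ and $D^T_M(T^{1-\kappa/2})\geq D^T_M(T)$. So \eqref{eq:fast} and \eqref{eq:slow} give
\begin{equation}\label{eq:sum}
n\geq D_X^T(1)\geq(1-\varepsilon)h+D^T_M(T)-\frac C{\log\tau_0}-o(1).
\end{equation}
For $t\in[T,2T]$ put $\theta\coloneqq(K+1)T_0-t$. As $KT_0\geq3T$, we have $\theta\geq T\geq T_0$. Parts (1) and (2) of Lemma~\ref{lem:dim} show
\[
\E\,\dm_M(\bar Y_t,T)\geq\E\,\dm_M(\bar Y_t,\theta)\geq\frac\theta{KT_0}\E\,\dm_M(\bar Y_{T_0},KT_0)\geq\frac1K\E\,\dm_M(\bar Y_{T_0},KT_0).
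\]
Insert this bound for $D_M^T(T)$ in \eqref{eq:sum}. Let $T_0\to\infty$, then $\tau_0\to\infty$, and finally $\varepsilon\to0$. \qed

\section{Rigidity results}
\subsection{Manifolds of infinite volume}
On a manifold of infinite volume, the gradient estimate stays sharp up to a constant at arbitrarily large times.

\begin{proposition}\label{prop:infinite}
If $\m(M)=\infty$, then $\limsup_{t\to\infty}\E\,\dm_M(Y_t,Kt)>0$ for every $K\geq1$ and every starting point $x\in M$.
\end{proposition}
\begin{proof}
Suppose that $\E\,\dm_M(Y_t,Kt)\to0$. By Lemma~\ref{lem:dim}(1) we may assume $K\geq24$. Parts (2) and (3) of that lemma give
\[
\II(Y_t;Y_{(K+1)t})\leq\frac1{2K}\E\,\dm_M(Y_t,Kt)\to0.
\]
The law of $(Y_t,Y_{(K+1)t})$ has density
\[
k_t(y,z)\coloneqq\frac{p_{Kt}(y,z)}{p_{(K+1)t}(x,z)}
\]
with respect to $\pi_t\coloneqq\nu_t\otimes\nu_{(K+1)t}$. By Pinsker's inequality, $\|k_t-1\|_{L^1(\pi_t)}\to0$. The denominator of $k_t$ equals $\int p_{Kt}(y',z)\d\nu_t(y')$. So Jensen's inequality, \eqref{eq:renyi} with $q=3$ and Proposition~\ref{prop:conc} give
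\[
\int k_t^3\d\pi_t\leq\iint\exp\Big(\frac{3d^2(y,y')}{2Kt}\Big)\d\nu_t(y)\d\nu_t(y')\leq C_n.
\]
By interpolation, $\|k_t-1\|_{L^2(\pi_t)}\to0$.

We now compare the heat flow with its own shift in time. Put
\[
u_t\coloneqq\frac{\mathrm d\nu_{t+1}}{\mathrm d\nu_t}-1,\qquad\chi(t)\coloneqq\|u_t\|_{L^2(\nu_t)}.
\]
By Jensen's inequality $\chi$ is non-increasing. Moreover $1+\chi(t)^2\leq\int e^{d^2(x,y)/2t}\d\nu_1(y)$ by \eqref{eq:renyi}, and this is finite for $t\geq16$ by Proposition~\ref{prop:conc}. Since $u_t$ has mean zero,
\[
u_{(K+1)t}(z)=\int\big(k_t(y,z)-1\big)u_t(y)\d\nu_t(y).
\]
Thus $\chi((K+1)t)\leq o(1)\chi(t)$, and so $\chi(t)=O(t^{-2})$. It follows that $\nu_j$ converges in total variation to a probability measure as the integer $j$ tends to infinity.

On the other hand, $\m(M)=\infty$ means that $\Delta$ has no kernel in $L^2$. Hence $p_j(x,\cdot)=P_{j-1}p_1(x,\cdot)\to0$ in $L^2$, and $\nu_j$ tends to zero on every compact set. This is a contradiction.
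\end{proof}

\subsection{Manifolds of finite volume}
Write $\Gamma_2(\varphi)\coloneqq|\nabla^2\varphi|^2+\Ric_\m(\nabla\varphi,\nabla\varphi)$. We use the following criterion \cite[Proposition 2.10]{Li}. If $\Gamma_2(\varphi)\equiv0$ for a non-constant smooth $\varphi$, then the weighted manifold is the product of a line with an affine potential and a weighted manifold with $\Ric_\m\geq0$, and $\nabla\varphi$ is tangent to the line.

\begin{lemma}\label{lem:split}
Let $Z$ be a weighted manifold with $\m(Z)=\infty$, and let $G$ be a countable group of isometries preserving $f$. Suppose that for every $\varepsilon>0$ there is a compact $A\subset Z$ with $\nu_t(GA)\geq1-\varepsilon$ for all $t\geq1$. Then $Z$ carries a non-constant smooth function $\varphi$ with $\Gamma_2(\varphi)\equiv0$.
\end{lemma}
\begin{proof}
The function $\dm_Z(\cdot,t)$ is bounded and $G$-invariant. By Proposition~\ref{prop:infinite} and the hypothesis, there are times $t_i\to\infty$ and points $y_i$ in a fixed compact set at which $\dm_Z(y_i,t_i)$ is bounded away from zero. So there are $c>0$ and bounded functions $F_i$ with
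\[
\Var_{\nu_{t_i}^{y_i}}F_i=2t_i,\qquad|\nabla P_{t_i}F_i|(y_i)\geq c.
\]

Let $Y$ start at $y_i$. Put $u_s\coloneqq P_{t_i-s}F_i$ and $e(s)\coloneqq\E|\nabla u_s|^2(Y_s)$. By It\^o's formula and Bochner's identity,
\[
\int_0^{t_i}e(s)\d s=t_i,\qquad e(s)=e(0)+2\int_0^s\E\,\Gamma_2(u_\sigma)(Y_\sigma)\d\sigma\quad\text{for }s<t_i.
\]
Hence $e\leq2$ on $[0,t_i/2]$. For large $i$ there is thus $s\in[2,t_i/2]$ such that $\varphi_i\coloneqq u_s$ satisfies
\[
\E\,\Gamma_2(\varphi_i)(Y_s)\leq4/t_i,\qquad\E|\nabla\varphi_i|^2(Y_s)\leq2,\qquad\E|\nabla\varphi_i|(Y_s)\geq c.
\]
The last bound follows from \eqref{eq:contr}.

We condition on $Y_{s-1}$. By the Paley--Zygmund inequality, $P_1|\nabla\varphi_i|(Y_{s-1})\geq c/2$ with probability at least $c^2/8$. By \eqref{eq:harnack}, the hypothesis of the lemma holds uniformly for the starting points $y_i$. Together with Markov's inequality, this gives a compact set $A$, a constant $C$ and points $z_i\in GA$ with
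\[
P_1\Gamma_2(\varphi_i)(z_i)\leq C/t_i,\qquad P_1|\nabla\varphi_i|^2(z_i)\leq C,\qquad P_1|\nabla\varphi_i|(z_i)\geq c/2.
\]
After composing with elements of $G$, we may assume $z_i\in A$.

On each compact set the kernels $p_1(z_i,\cdot)$ are bounded above and away from zero, uniformly in $i$. After subtracting constants, $(\varphi_i)$ is therefore bounded in $W^{2,2}_{\mathrm{loc}}$, and $\Gamma_2(\varphi_i)\to0$ in $L^1_{\mathrm{loc}}$. A subsequence converges in $W^{1,2}_{\mathrm{loc}}$ to a function $\varphi$ with vanishing Hessian. This function is smooth and satisfies $\Gamma_2(\varphi)\equiv0$. The measures $\nu_1^{z_i}$ are tight, so the last two bounds give $\int_B|\nabla\varphi_i|\d\nu_1^{z_i}\geq c/4$ on a fixed ball $B$. Hence $\varphi$ is not constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The gradients of the functions $\varphi$ on $X$ with $\Gamma_2(\varphi)\equiv0$ form a vector space $V$ of parallel fields. Let $k\coloneqq\dim V$. Applying the splitting criterion $k$ times, we get
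\[
X=\R^k\times Z,\qquad f=\ell+f_Z,
\]
where $\ell$ is affine on $\R^k$, and $Z$ has no non-constant function with $\Gamma_2\equiv0$. The group $\Gamma$ preserves $V$, so it acts by product maps $\gamma=(\gamma_1,\gamma_2)$.

The field $\nabla\ell$ is the $V$-component of $\nabla f$, hence it descends to $M$. Its flow at time $s$ multiplies the measure by $e^{-s|\nabla\ell|^2}$. Since $\m(M)<\infty$, $\ell$ is constant. Thus each $\gamma_2$ preserves $f_Z$.

For a Borel set $A\subset M$ and $t\geq1$, \eqref{eq:harnack} gives on $M$
\[
P_t1_A(\bar x)^2\leq e^{1/2}\inf_{B(\bar x,1)}P_t1_A\leq e^{1/2}\frac{\m(A)}{\m(B(\bar x,1))}.
\]
So the laws of $\bar Y_t$, $t\geq1$, are tight. The $Z$-component of $Y$ is the diffusion of $Z$. It therefore satisfies the tightness hypothesis of Lemma~\ref{lem:split}, with $G=\{\gamma_2:\gamma\in\Gamma\}$. By that lemma, $\m_Z(Z)<\infty$.

A ball containing more than half of the mass of $Z$ meets all its translates, so $G$ has bounded orbits. Since $\Gamma$ acts properly on $X$, it acts properly on $\R^k$. Thus $\gamma\mapsto\gamma_1$ has a finite kernel $\Gamma_0$ and a discrete image $\Gamma_1$. Moreover,
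\[
\mathcal L^k(\R^k/\Gamma_1)\,\m_Z(Z)=|\Gamma_0|\,\m(M)<\infty.
\]
By Bieberbach's theorem, $\Gamma_1$ is crystallographic. In particular, $\Gamma$ is virtually $\Z^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hirsch}]
Write $\Gamma=G/G_0$ with $G\leq\pi_1(M)$. Then $\Gamma$ acts by deck transformations on $X\coloneqq\widetilde M/G_0$, and $X/\Gamma$ covers $M$. By Proposition~\ref{prop:subexp}, $\Gamma$ has subexponential word growth. A finitely generated solvable group of subexponential growth is virtually nilpotent, by the theorem of Milnor and Wolf \cite{MilnorS,Wolf}. Passing to a subgroup of finite index, we may assume that $\Gamma$ is torsion-free and nilpotent. Theorem~\ref{thm:rank} then gives $h(\Gamma)\leq n$.

If $h(\Gamma)=n$, then Theorem~\ref{thm:rank} and Proposition~\ref{prop:infinite} show that $X/\Gamma$ has finite weighted volume. Theorem~\ref{thm:finite} applies with $k=h(\Gamma)=n$. So $X=\R^n$, $f$ is constant, and $X/\Gamma$ is compact. Hence $M$ is compact and flat.
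\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:betti}]
If $b_1(M)\geq k$, then $H_1(M;\Z)$ contains $\Z^k$, which is thus a quotient of a subgroup of $\pi_1(M)$. So $k\leq n$. If $k=n$, then $M$ is compact and flat with constant $f$, and it is a torus by Bochner's theorem. The converse is clear.
\end{proof}

\subsection{Remarks on nilmanifolds}
The construction below adapts the collapsing metrics of Wei \cite{Wei}. Here the weight takes over the role of her auxiliary sphere.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
A virtually abelian, torsion-free nilpotent group is abelian, so the condition is necessary by Theorem~\ref{thm:hirsch}. Tori and products with Euclidean spaces reduce the converse to the case $h(\Gamma)=n-1\geq1$.

Let $\Sigma$ be the nilmanifold with fundamental group $\Gamma$. Choose an invariant frame $e_1,\dots,e_{n-1}$ with $[e_i,e_j]\in\mathrm{span}\{e_k:k>\max(i,j)\}$, and let $\theta_i$ be the dual coframe. On $\R\times\Sigma$ consider the complete metric
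\[
g\coloneqq\mathrm dr^2+\sum_i\rho(r)^{-2a_i}\theta_i^2,\qquad a_i\coloneqq3^i,\qquad\rho(r)\coloneqq1+\log(1+e^r).
\]
Put $\phi\coloneqq\rho'/\rho>0$, and write the potential as $f=-w(r)-\sum_ia_i\log\rho$.

In the orthonormal frame $E_i\coloneqq\rho^{a_i}e_i$, the structure constants of a slice are $O(\rho^{-1})$, because $a_k-a_i-a_j\geq1$ for $k>\max(i,j)$. So the Ricci tensor $\Ric^r$ of the slice has norm at most $C\rho^{-2}$. The Gauss and Riccati equations give
\begin{align*}
\Ric_\m(\partial_r,\partial_r)&=-w''-\phi^2\textstyle\sum_ia_i^2,\\
\Ric_\m(E_i,E_j)&=\Ric^r(E_i,E_j)+a_i(\phi'+w'\phi)\delta_{ij}.
\end{align*}
By the Codazzi equation, $\Ric_\m(\partial_r,E_i)$ is a combination of the numbers $\langle[E_i,E_j],E_j\rangle$, all of which vanish.

As $r\to+\infty$ we have $\phi\sim r^{-1}$ and $\phi'\sim-r^{-2}$. Thus the continuous function $(C\rho^{-2}-\phi')/\phi$ is bounded above on $[0,\infty)$, and it has a smooth non-increasing strict majorant $v$ on $\R$. Choose $w$ with
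\[
w'(r)=v(r)+\Big(1+\sum_ia_i^2\Big)\int_r^\infty\phi^2(s)\d s.
\]
Then $\phi'+w'\phi>C\rho^{-2}$ and $-w''>\phi^2\sum_ia_i^2$. Hence $\Ric_\m>0$.
\end{proof}

\appendix
\section{Proofs of the auxiliary estimates}
\begin{proof}[Proof of Proposition~\ref{prop:conc}]
We follow Bamler's choice of variation fields \cite{Bamler}. Let $\mathcal L\coloneqq\Delta_y+\Delta_z$ on $X\times X$. For $y\neq z$, let $\sigma\colon[0,d]\to X$ be a minimal unit-speed geodesic from $y$ to $z$, with a parallel orthonormal normal frame $(E_i)$. Use the fields $\cos(\pi s/2d)E_i$ to move $y$, and the fields $\sin(\pi s/2d)E_i$ to move $z$. In the sum of the second variations, the Ricci terms add up to $-\int\Ric(\dot\sigma,\dot\sigma)$. The two drift terms add up to $-\int\nabla^2f(\dot\sigma,\dot\sigma)$. So, in the barrier sense,
\[
\mathcal Ld\leq\frac{(n-1)\pi^2}{4d}-\int_0^d\Ric_\m(\dot\sigma,\dot\sigma)\d s,\qquad\mathcal Ld^2\leq H\coloneqq\frac{(n-1)\pi^2}2+4.
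\]
The second bound also holds on the diagonal, where $\mathcal Ld^2=4n$. Since $|\nabla d^2|^2=8d^2$ for the barriers, the function
\[
\Psi(s,y,z)\coloneqq\Big(\frac{2t}{t+s}\Big)^{H/8}\exp\Big(\frac{d^2(y,z)}{8(t+s)}\Big)
\]
satisfies $(\partial_s+\mathcal L)\Psi\leq0$ in the barrier sense. It is positive, so the comparison principle on an exhaustion gives $\E\,\Psi(t,Y_t,Y_t^*)\leq\Psi(0,Y_0,Y_0)=2^{H/8}$. The bound on the second moment follows by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:BM}]
The induction follows Tao's proof of the Brunn--Minkowski inequality in nilpotent Lie groups \cite{Tao}; for the discrete abelian case compare \cite{GMRSZ}. Call a finite subset $U$ of a group $G$ \emph{$k$-expanding in $G$} if
\[
|AUB|\geq2^k|A|^{1/2}|B|^{1/2}\quad\text{for all finite }A,B\subset G.
\]
Let $U$ be $k$-expanding in a subgroup $G_0\leq G$.

1) The set $U$ is $k$-expanding in $G$. Split $A$ into pieces $A_i$ along left cosets of $G_0$, and $B$ into pieces $B_j$ along right cosets. For fixed $j$ the sets $A_iUB_j$ are disjoint. Hence
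\[
|AUB|\geq2^k\max_j|B_j|^{1/2}\sum_i|A_i|^{1/2}.
\]
Multiply this by the same inequality with the roles of $A$ and $B$ exchanged.

2) If $G_0$ is normal and $G/G_0$ is infinite cyclic, generated by the class of $s$, then $U\{1,s\}$ is $(k+1)$-expanding in $G$. For $\xi\in\R$, let $\alpha(\xi)$, $\beta(\xi)$ and $\omega(\xi)$ be the numbers of elements of $A$, $B$ and $AU\{1,s\}B$ in the coset $s^{\lfloor\xi\rfloor}G_0$. Since $\lfloor\xi+\zeta\rfloor-\lfloor\xi\rfloor-\lfloor\zeta\rfloor\in\{0,1\}$, we have
\[
\omega(\xi+\zeta)\geq2^k\alpha(\xi)^{1/2}\beta(\zeta)^{1/2}.
\]
The Pr\'ekopa--Leindler inequality gives $\int\omega\geq2^{k+1}(\int\alpha\int\beta)^{1/2}$, which is the claim.

3) Let $G$ be generated by the elements moving $y$ by at most $r$. It has Hirsch length $h$ and nilpotency class at most $h$. List the iterated commutators of these generators of weight at most $h$ as $w_1,w_2,\dots$, in order of decreasing weight. Each $\langle w_1,\dots,w_j\rangle$ lies between two consecutive terms of the lower central series. So these subgroups form a normal series of $G$ with cyclic factors, exactly $h$ of which are infinite.

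Start from $\{1\}$, which is $0$-expanding, and apply 1) and 2) along the series. We obtain an $h$-expanding set $U$ whose elements are products of at most $h$ of the $w_j$. These elements move $y$ by at most $C'r$, where $C'\coloneqq h4^h$. By 1), $U$ is $h$-expanding in $\Gamma$. Taking $A=B=\{\gamma:d(y,\gamma y)\leq\rho\}$ gives
\[
N_\Gamma(y,2\rho+C'r)\geq2^hN_\Gamma(y,\rho).
\]
By iteration, $N_\Gamma(y,2^j(1+C')\rho)\geq2^{jh}N_\Gamma(y,\rho)$ for $\rho\geq r$ and all $j\geq0$. The lemma follows.
\end{proof}

\end{document}
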